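\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\lra}[1]{\langle #1 \rangle}
\newcommand{\ho}{\widehat{\omega}}
\newcommand{\Bg}{\widetilde{\Box}_g}
\newcommand{\pb}{\overline{\partial}}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Wave operators for the Einstein vacuum equations with large radiation fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth Bondi news function which is a symbol of order less than $-1$ in the retarded time is radiated by an asymptotically flat, future geodesically complete solution of the Einstein vacuum equations in $1+3$ dimensions. No smallness or symmetry is assumed. The proof has three parts. First, we choose a gauge in which the asymptotic profile is a stationary solution of Yu's geometric reduced system. Second, we solve the reduced Einstein equations backward from infinite time, by means of a weighted energy estimate that is valid for large profiles. Third, we show that the gauge condition propagates from infinite time.
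\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the scattering problem for the Einstein vacuum equations
\begin{equation}\label{eve}
\Ric(g)=0,
\end{equation}
where $g$ is a Lorentzian metric on a region $\{t\geq T_0\}$ of $\R^{1+3}_{t,x}$. Greek indices run over $0,1,2,3$, Latin indices run over $1,2,3$, and repeated indices are summed. We write $m=\mathrm{diag}(-1,1,1,1)$, $r=|x|$ and $\omega=x/r$.

Christodoulou and Klainerman \cite{CK} proved that small asymptotically flat perturbations of Minkowski space disperse. Lindblad and Rodnianski \cite{LR} later gave a proof in wave coordinates. The radiation that leaves such a spacetime is recorded by the \emph{news function}, a symmetric traceless tensor on the sphere which depends on the retarded time. In the formal expansions that go back to Bondi, van der Burg and Metzner \cite{BBM}, this tensor is free data. The existence of wave operators is the statement that it really is free: given the news on all of future null infinity, there should be an asymptotically flat solution of \eqref{eve} which radiates it and leaves nothing behind.

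We prove this statement for news functions of arbitrary size, at every decay rate beyond $-1$. Our backward scheme and the normalization of our profile come from Yu's construction \cite{Yu} of modified wave operators for the scalar model $g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0$. Yu derives a reduced system in a coordinate $q$ that solves the eikonal equation, solves it explicitly with a profile that vanishes deep inside the light cone, and corrects the resulting approximate solution by a backward Cauchy problem. For \eqref{eve} we must in addition deal with the gauge, with the constraints, and with the lack of a small parameter.

\subsection{Background}
Let $\Gamma_{\lambda\alpha\beta}=\frac12(\partial_\alpha g_{\beta\lambda}+\partial_\beta g_{\alpha\lambda}-\partial_\lambda g_{\alpha\beta})$, $\Gamma_\lambda=g^{\alpha\beta}\Gamma_{\lambda\alpha\beta}$ and $\Bg=g^{\kappa\lambda}\partial_\kappa\partial_\lambda$. Every metric satisfies the identity (see e.g.\ \cite{LSKOR})
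\begin{equation}\label{ric}
\begin{aligned}
\Ric_{\alpha\beta}&=-\tfrac12\Bg g_{\alpha\beta}+\nabla_{(\alpha}\Gamma_{\beta)}+Q_{\alpha\beta}(g),\\
Q_{\alpha\beta}(g)&:=g^{\kappa\lambda}g^{\nu\sigma}\left(\partial_\nu g_{\kappa\alpha}\,\partial_\sigma g_{\lambda\beta}-\Gamma_{\alpha\kappa\nu}\Gamma_{\beta\lambda\sigma}\right).
\end{aligned}
\end{equation}
Here parentheses denote the symmetric part, and $\nabla_\alpha\Gamma_\beta=\partial_\alpha\Gamma_\beta-\Gamma^\lambda_{\alpha\beta}\Gamma_\lambda$. Given functions $W_\alpha(t,x)$, the generalized wave gauge \cite{Fr85} is the condition $\Gamma_\alpha=W_\alpha$. In this gauge \eqref{eve} becomes the quasilinear wave system
\begin{equation}\label{red}
P_{\alpha\beta}(g):=\Bg g_{\alpha\beta}-2Q_{\alpha\beta}(g)-2\nabla_{(\alpha}W_{\beta)}=0.
\end{equation}
Wave coordinates correspond to $W=0$. In that case \eqref{red} satisfies only the weak null condition. Lindblad \cite{Li17} showed that the light cones of forward solutions bend logarithmically, and that one component of $r(g-m)$ grows logarithmically.

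Several parts of the backward problem for \eqref{eve} are understood. The conformal method \cite{Fr86} gives solutions near a cut of null infinity (K\'ann\'ar \cite{Ka}), and near timelike infinity when the data are smooth in a conformal compactification (Chru\'sciel and Paetz \cite{CP}). Christodoulou \cite{Ch} prescribes large data on a bounded interval of null infinity adjacent to a flat region. Kadar and Kehrberger \cite{KK} solve a scattering problem in a neighborhood of spacelike infinity, with data on null infinity and on a null cone. Dafermos, Holzegel and Rodnianski \cite{DHR} construct black holes from exponentially decaying scattering data. Wang \cite{Wa} treats small radiation fields in space dimensions $n\geq4$, where the long range effects are absent.

For polynomially decaying data on the whole of null infinity in three space dimensions, the results known to us concern model equations. Lindblad and Schlue \cite{LS} treat semilinear models of \eqref{red}, and Yu \cite{Yu} treats the scalar quasilinear model. In \cite{Yu2}, Yu extends \cite{Yu} to general systems. That theorem requires a small amplitude, decay of the transversal derivative of the profile faster than $|q|^{-2}$ inside the cone, and a uniform bound on that derivative which fails for \eqref{red} with $W=0$. To our knowledge, the problem for \eqref{eve} itself has been open even for small data.

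\subsection{Asymptotic equations}
Put $\ho=(-1,\omega)$ and $L=\partial_t+\partial_r$. Following \cite{Yu}, we let $q$ be an optical function, set $\mu=q_t-q_r$ and $s=\ln t$, and make the ansatz
\begin{equation}\label{ansatz}
g\approx m+r^{-1}U(s,q,\omega),\qquad W\approx r^{-2}\W(s,q,\omega)\,\ho.
\end{equation}
The gauge condition holds to leading order if $U_q$ is traceless and annihilates $L$. In Section \ref{sae} we derive, for such $U_q$, the reduced system
\begin{equation}\label{grs}
\left\{\begin{array}{l}
\partial_s\mu=-\frac14\mu^2\,\partial_qU(L,L)=0,\\[.2cm]
\partial_s(\mu U_q)=\left(\frac18\mu^2|U_q|^2+\mu\W_q\right)\ho\otimes\ho.
\end{array}\right.
\end{equation}
We start from $(\mu,U_q)=(-2,A)$. If $\W=0$, then $U_q$ grows linearly in $s$. If $\W_q=\frac14|A|^2$, then the solution is stationary. Moreover, the normalization $U\to0$ as $q\to-\infty$, used in \cite{Yu}, forces $U(L,L)=0$, so the optical function is simply $r-t$. Both long range effects have now disappeared.

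Outside Section \ref{sec3.2}, we therefore set from now on
\[q=r-t,\qquad \rho=t+r,\qquad \lra{q}=(1+q^2)^{1/2},\qquad q_\pm=\max\{\pm q,0\}.\]

\begin{defn}
Let $0<\gamma\leq1$. \emph{Scattering data} of order $\gamma$ is a smooth symmetric matrix $A_{ij}(q,\omega)$ on $\R\times\mathbb{S}^2$ such that
\begin{equation}\label{data}
A_{ij}\omega_j=0,\qquad A_{ii}=0,\qquad |\partial_q^a\partial_\omega^bA|\leq C_{a,b}\lra{q}^{-1-\gamma-a}\quad\text{for all }a,b.
\end{equation}
We set $A_{0\alpha}=0$ and $|A|^2=A_{ij}A_{ij}$.
\end{defn}

Up to sign, $A$ is the news function. Fix $\psi\in C_c^\infty((1/2,3/2))$ with $\psi=1$ on $[3/4,5/4]$, and write $\psi$ for $\psi(r/t)$. The \emph{asymptotic profile} $U$, the approximate solution $g_{app}$ and the gauge source $W$ are
\begin{equation}\label{profile}
\begin{gathered}
U(q,\omega)=\int_{-\infty}^qA(p,\omega)\,dp,\qquad \W(q,\omega)=\frac14\int_{-\infty}^q|A(p,\omega)|^2\,dp,\\
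h=\psi r^{-1}U,\qquad g_{app}=m+h,\qquad W_\alpha=\psi r^{-2}\W\,\ho_\alpha.
\end{gathered}
\end{equation}

\subsection{The main result}
Let $Z^I$ denote a product of $|I|$ translations, rotations, boosts and scalings, acting on Cartesian components. Let $w=\rho^\gamma\lra{q_-}^{1+\gamma/2}\lra{q_+}^{-\gamma/2}$.

\begin{thm}\label{mthm}
Let $A$ be any scattering data of order $\gamma\in(0,1]$. There are $T_0>1$ and a smooth solution $g$ of \eqref{eve} on $[T_0,\infty)\times\R^3$ with the following properties, in which $v=g-g_{app}$.
\begin{enumerate}[{\normalfont (i)}]
\item We have $\Gamma_\alpha=W_\alpha$, and for every $I$
\[\sup_{t\geq T_0}\int w|\partial Z^Iv|^2\,dx+\int_{T_0}^\infty\!\!\int\frac{w}{\rho}\Big(|\partial Z^Iv|^2+\frac{|Z^Iv|^2}{\lra{q}^2}\Big)dx\,dt<\infty.\]
\item For every $I$,
\[|Z^I(g-m)|\lesssim_I\rho^{-1},\qquad |Z^Iv|\lesssim_I\rho^{-1-\gamma/2}\lra{q_+}^{3/4}.\]
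\item The metric is future causally geodesically complete. Along each future directed null geodesic, $(q,\omega)$ tends to a point $(q_*,\omega_*)\in\R\times\mathbb{S}^2$, and the curvature satisfies
\[r\,R_{0i0j}\longrightarrow-\tfrac12\partial_qA_{ij}(q_*,\omega_*).\]
Every point of $\R\times\mathbb{S}^2$ arises in this way.
\item Each slice $\{t=\mathrm{const}\}$ is asymptotically flat, with $\partial^k(g-m)=O(r^{-1-k})$ as $r\to\infty$. Its ADM energy equals
\[\frac1{32\pi}\int_{\R}\int_{\mathbb{S}^2}|A(q,\omega)|^2\,d\omega\,dq.\]
\end{enumerate}
Moreover, $g$ is the only smooth solution of \eqref{eve} on $[T_0,\infty)\times\R^3$ that satisfies {\normalfont (i)} and {\normalfont (ii)}.
\end{thm}

\begin{rmk}
We comment on the scope of the theorem.

(1) The constants in \eqref{data} are arbitrary, so the energy in (iv) can be as large as we like. A larger $A$ only requires a larger $T_0$. We make no claim about the past of the slice $\{t=T_0\}$.

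(2) The rate found in \cite{CK} for the forward problem corresponds to $\gamma=1/2$. The assumption $\gamma>0$ is what makes the memory $\int A\,dq$ finite. We impose no condition on the memory or on the angular distribution of the radiated energy.

(3) Part (iii) identifies the scattering data through null geodesics and curvature, so $A$ is not an artifact of the gauge. Part (iv) says that all of the energy is radiated.

(4) Uniqueness is asserted only in the gauge $\Gamma=W$. We do not claim that the $1/r$ part of the initial metric is that of Schwarzschild, and we do not address asymptotic completeness.
\end{rmk}

\subsection{Idea of the proof}
The choice of $W$ gives $P(g_{app})=O(t^{-3})$. Using a gauge source to cancel the worst quadratic term is an idea that appears, for forward problems, in Huneau \cite{Hu} and in Duarte, Feng, Gasper\'in and Hilditch \cite{DFGH}. As in \cite{Yu}, we switch off the error $P(g_{app})$ for $t\geq2T$, solve backward for a correction $v^T$ that vanishes there, and let $T\to\infty$.

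The linearized equation has coefficients of size $Ct^{-1}$, where $C$ is large. Gronwall's inequality would lose a factor $T^C$. However, the terms of this size are triangular: the contraction of $v$ with $L$ drives the angular components, these two drive the remaining ones, and nothing feeds back. This structure is familiar from the small data forward theory \cite{LR,HV,Ke}. We estimate the first two groups of components with a slightly weaker weight. The error made by projecting onto them then gains a negative power of $T_0$, which plays the role of the small parameter.

Our weights combine Alinhac's ghost weight \cite{Al} with growth inside the cone, as in \cite{LS,Yu2}. The Poincar\'e lemmas of \cite{Li08,Yu} use the vanishing of the solution on one side of a cone, which is not available here. We replace them by a spacetime inequality.

Finally, $\Gamma-W$ solves a homogeneous wave equation by the Bianchi identity. It decays fast enough for the backward energy estimate to show that it is zero. In particular, we never have to solve the constraint equations.

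\section{Preliminaries}

\subsection{Notations}
Implicit constants may depend on $A$, $\gamma$, the cutoff functions and the number of derivatives taken. They do not depend on $T_0$, $T_1$ or $T$. We take $T_0$ sufficiently large in terms of $A$ and $\gamma$. In particular $t\geq1$, so $\lra{q}\lesssim\rho$.

Indices are raised with $m$, except in $g^{\alpha\beta}$, $\Gamma^\lambda_{\alpha\beta}$ and covariant formulas. Thus $\ho_\alpha=\partial_\alpha q$, $L^\alpha=m^{\alpha\beta}\ho_\beta$ and $L^\alpha\ho_\alpha=0$. Let $\Pi_{ij}=\delta_{ij}-\omega_i\omega_j$ and $\Pi_{0\alpha}=0$, so that $A=\Pi A\Pi$. The derivatives tangent to the outgoing cones are
\[\pb_\alpha=\partial_\alpha+\ho_\alpha\partial_t,\qquad |\pb\phi|^2=|\partial\phi|^2+2\phi_t\phi_r.\]
We write $\Box=m^{\alpha\beta}\partial_\alpha\partial_\beta$, and we fix $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$.

\subsection{Commuting vector fields}
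The fields $Z$ are $\partial_\alpha$, $\Omega_{ij}=x_i\partial_j-x_j\partial_i$, $x_i\partial_t+t\partial_i$ and $S=t\partial_t+r\partial_r$. They span a Lie algebra, and $[Z,\partial_\alpha]$ is a constant combination of translations. We have $\Box Z=\widehat Z\Box$, where $\widehat S=S+2$ and $\widehat Z=Z$ otherwise. Set
\[[\phi]_n=\sum_{|J|\leq n}\left(|\partial Z^J\phi|+\lra{q}^{-1}|Z^J\phi|\right),\qquad [\phi]_{-1}=0.\]

\subsection{Several pointwise bounds}
We use three standard facts; see \cite{Ho,So}. The first is
\begin{equation}\label{dz}
|\partial\phi|\lesssim\lra{q}^{-1}\sum_{|I|=1}|Z^I\phi|,\qquad\text{and hence}\qquad|\partial^2Z^J\phi|\lesssim\lra{q}^{-1}[\phi]_{|J|+1}.
\end{equation}
The second is the Klainerman--Sobolev inequality: if $\phi$ vanishes for large $|x|$, then
\begin{equation}\label{ks}
\rho\lra{q}^{1/2}|\phi(t,x)|\lesssim\sum_{|I|\leq2}\norm{Z^I\phi(t)}_{L^2}.
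\end{equation}
The third follows from the positivity of the fundamental solution and the formula for radial solutions. If $\phi$ vanishes for large $t$ and $|\Box\phi|\leq f(t+r,t-r)$, then
\begin{equation}\label{adv}
|\phi(t,x)|\leq\frac1{4r}\int_{t+r}^\infty\int_{t-r}^{t+r}\xi f(\xi,\eta)\,d\eta\,d\xi.
\end{equation}

\subsection{A function space}
Let $\C=\{t/2\leq r\leq3t/2\}$. We say that a smooth function $f$, defined for large $t$, belongs to $S^{k,l}$ if it is supported in $\C$ and
\[|Z^If|\lesssim_I t^k\lra{q}^l\lra{q_-}^{-\gamma}\qquad\text{for all }I.\]

\begin{lem}\label{sym}
{\rm(a)} We have $S^{k,l}S^{k',l'}\subset S^{k+k',l+l'}$ and $\partial S^{k,l}\subset S^{k,l-1}$. If $f\in S^{k,l}$ vanishes for $|q|<t/4$, then $f\in S^{k-1,l+1}$.

{\rm(b)} Suppose that $|\partial_q^a\partial_\omega^bF(q,\omega)|\lesssim\lra{q}^{l-a}\lra{q_-}^{-\gamma}$ for all $a,b$. Then $\psi r^kF\in S^{k,l}$, and
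\[\partial_\alpha(\psi r^kF)=\psi r^k\ho_\alpha F_q\mod S^{k-1,l}.\]
\end{lem}
\begin{proof}
Part (a) follows from Leibniz's rule and \eqref{dz}. For (b), note that $Z$ maps a function homogeneous of degree $j$ in $(t,x)$ to one of degree $j$ or $j-1$. Also, $Zq$ equals $f_0$ or $qf_0$, where $f_0$ is smooth on $\C$ and homogeneous of degree zero. The chain rule gives the first claim. For the second, a derivative falling on $\psi$, $r^k$ or $\omega$ lowers the degree by one.
\end{proof}

\section{The Derivation of the Asymptotic Equations}\label{sae}

\subsection{The quadratic terms}
Replace $g^{\kappa\lambda}g^{\nu\sigma}$ by $m^{\kappa\lambda}m^{\nu\sigma}$ in the definition of $Q$. The result is a quadratic form in $\partial g$. Let $Q_0$ be the associated symmetric bilinear form.

\begin{lem}\label{alg}
Let $A,B$ be symmetric tensors with $A_{\alpha\beta}L^\beta=0$. The value of $Q_0$ on the gradients $\ho_\lambda A_{\alpha\beta}$ and $\ho_\lambda B_{\alpha\beta}$ is
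\[-\tfrac14\ho_\alpha\ho_\beta A^{\kappa\lambda}B_{\kappa\lambda}+\tfrac12\ho_{(\alpha}A_{\beta)}^{\ \kappa}B_{\kappa\lambda}L^\lambda.\]
\end{lem}
\begin{proof}
The first term of $Q$ contains the factor $L^\nu\ho_\nu=0$. For the second, put
\[a_{\alpha\kappa\nu}=\ho_\kappa A_{\alpha\nu}+\ho_\nu A_{\alpha\kappa}-\ho_\alpha A_{\kappa\nu},\]
and define $b$ from $B$ in the same way. Since $a_{\alpha\kappa\nu}L^\kappa=0$, we have
\[a_\alpha{}^{\kappa\nu}b_{\beta\kappa\nu}=-\ho_\beta a_\alpha{}^{\kappa\nu}B_{\kappa\nu}=\ho_\alpha\ho_\beta A^{\kappa\nu}B_{\kappa\nu}-2\ho_\beta A_\alpha^{\ \kappa}B_{\kappa\nu}L^\nu.\]
Now symmetrize in $\alpha,\beta$ and multiply by $-1/4$.
\end{proof}

\subsection{The reduced system}\label{sec3.2}
This subsection is formal. It explains the choice \eqref{profile} and is not used in the proofs. Let $q$ solve $g^{\alpha\beta}q_\alpha q_\beta=0$, assume \eqref{ansatz}, and neglect angular derivatives. Then $\partial_\alpha q\approx-\frac12\mu\ho_\alpha$. The computation in \cite[Section 3.1]{Yu}, with the scalar $G(\omega)U$ replaced by $U(L,L)$, gives
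\[q_t+q_r\approx-\frac{\mu}{4r}U(L,L),\qquad \partial_s\mu\approx-\frac14\mu^2\partial_qU(L,L),\qquad \Bg g\approx-r^{-2}\partial_s(\mu U_q).\]
If $U_q$ is traceless and annihilates $L$, then $\Gamma_\alpha=O(r^{-2})$. By Lemma \ref{alg} and the chain rule,
\[Q(g)\approx-\frac{\mu^2|U_q|^2}{16r^2}\,\ho\otimes\ho,\qquad \nabla_{(\alpha}W_{\beta)}\approx-\frac{\mu\W_q}{2r^2}\,\ho_\alpha\ho_\beta.\]
Inserting these expressions in \eqref{red} yields \eqref{grs}. For $\W=0$ the solution with data $(-2,A)$ is $\mu=-2$, $U_q=A-\frac s4|A|^2\ho\otimes\ho$. For $\W$ as in \eqref{profile} it is $\mu=-2$, $U_q=A$. In the latter case $U(L,L)=0$, so $q_t+q_r\approx0$ and we may take $q=r-t$.

\section{The Asymptotic Profile and the Approximate Solution}

\begin{prop}\label{app}
We have $h\in S^{-1,0}$, $W\in S^{-2,0}$, and
\begin{equation}\label{dh}
\partial_\lambda h=\psi r^{-1}\ho_\lambda A\mod S^{-2,0},\qquad \partial_\kappa\partial_\lambda h=\psi r^{-1}\ho_\kappa\ho_\lambda A_q\mod S^{-2,-1}.
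\end{equation}
Moreover,
\[\partial^\alpha h_{\alpha\beta}\in S^{-2,0},\qquad\Gamma_\alpha(g_{app})\in S^{-2,0},\qquad P(g_{app})\in S^{-3,0}.\]
\end{prop}
\begin{proof}
By \eqref{data}, Lemma \ref{sym}(b) applies to $U$ and $\W$ with $l=0$, and to $\ho A$ with $l=-1$. This gives $h\in S^{-1,0}$, $W\in S^{-2,0}$ and \eqref{dh}. Since $A$ annihilates $L$ and $h$ is traceless, the claims about $\partial^\alpha h_{\alpha\beta}$ and $\Gamma_\alpha(g_{app})$ follow.

We turn to $P(g_{app})$. We have $\Box(r^{-1}U)=r^{-3}\Delta_\omega U$. Hence $\Box h-\psi r^{-3}\Delta_\omega U$ vanishes for $|q|<t/4$, and it lies in $S^{-2,-1}$ by \eqref{dh}. So $\Box h\in S^{-3,0}$. Next, $h^{\kappa\lambda}\ho_\kappa=0$ and \eqref{dh} give $h^{\kappa\lambda}\partial_\kappa\partial_\lambda h\in S^{-3,-1}$. The terms of cubic and higher order in $h$, and the term $\Gamma^\lambda_{\alpha\beta}W_\lambda$, also lie in $S^{-3,-1}$. Finally, Lemmas \ref{alg} and \ref{sym} show that, modulo $S^{-3,0}$,
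\[Q_0(\partial h,\partial h)_{\alpha\beta}=-\frac{\psi^2|A|^2}{4r^2}\ho_\alpha\ho_\beta,\qquad\partial_{(\alpha}W_{\beta)}=\frac{\psi|A|^2}{4r^2}\ho_\alpha\ho_\beta.\]
The sum of the two right hand sides lies in $S^{-2,-2}$ and vanishes for $|q|<t/4$. It therefore lies in $S^{-3,0}$ as well.
\end{proof}

We next expand $P$ around $g_{app}$. Let $g=g_{app}+v$ with $|v|$ small. Define the matrix $K$ and the linear operator $\LL$ by
\[g^{\kappa\lambda}=m^{\kappa\lambda}-h^{\kappa\lambda}+K^{\kappa\lambda},\qquad \LL\phi=\phi^{\kappa\lambda}\partial_\kappa\partial_\lambda h+4Q_0(\partial h,\partial\phi).\]
Then $K$ is a smooth function of $(h,v)$, with $K=O(|v|+|h|^2)$. Taylor's formula gives
\begin{equation}\label{expand}
P(g)-P(g_{app})=\Bg v-\LL v-\mathcal R(v).
\end{equation}
Here $\mathcal R(v)$ is a finite sum of terms, each of which is a smooth function of $(h,v)$ times one of the monomials
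\begin{equation}\label{mono}
(\partial v)^2,\quad v\,\partial h\,\partial v,\quad v^2\partial^2h;\qquad h\,\partial h\,\partial v,\quad W\partial v,\quad vh\,\partial^2h,\quad v(\partial h)^2,\quad vW\partial h.
\end{equation}

The operator $\LL$ contains all the terms that are borderline. We isolate its principal part.

\begin{lem}\label{tri}
For a symmetric tensor $\phi$, put $\phi^{(1)}_\alpha=\psi\phi_{\alpha\beta}L^\beta$ and $\phi^{(2)}=\psi\Pi\phi\Pi$. There is a linear operator $\mathcal B$ such that
\begin{gather}
|\LL\phi|\lesssim\rho^{-1}\lra{q}^{-1}[\phi]_0,\qquad|\LL\phi-\mathcal B\phi|\lesssim\rho^{-1}\lra{q}^{-1}|\pb\phi|+\rho^{-2}[\phi]_0,\label{b0}\\
(\mathcal B\phi)_{\alpha\beta}L^\beta=0,\qquad|\Pi(\mathcal B\phi)\Pi|\lesssim\rho^{-1}[\phi^{(1)}]_0,\label{b1}\\
|\mathcal B\phi|\lesssim\rho^{-1}\lra{q}^{-1}\big([\phi^{(1)}]_0+[\phi^{(2)}]_0\big)+\rho^{-2}[\phi]_0.\label{b2}
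\end{gather}
\end{lem}
\begin{proof}
Set
\[(\mathcal B\phi)_{\alpha\beta}=\frac\psi r\Big(\phi_{\kappa\lambda}L^\kappa L^\lambda\,\partial_qA_{\alpha\beta}+\ho_\alpha\ho_\beta A^{\kappa\lambda}\partial_t\phi_{\kappa\lambda}-2\ho_{(\alpha}A_{\beta)}^{\ \kappa}L^\lambda\partial_t\phi_{\kappa\lambda}\Big).\]
To get \eqref{b0}, use \eqref{dh}, write $\partial_\lambda\phi=-\ho_\lambda\phi_t+\pb_\lambda\phi$, and apply Lemma \ref{alg} with $B=-\phi_t$. All three terms of $\mathcal B\phi$ annihilate $L$, and $\Pi$ annihilates $\ho$. This proves \eqref{b1}. For \eqref{b2}, we use $A=\Pi A\Pi$, $\partial_t\omega=0$ and $|\partial_t\psi|\lesssim\rho^{-1}$.
\end{proof}

\section{Energy estimates and Poincar\'e's lemma}\label{sep}

\subsection{Setup}
Fix $T_1\geq T_0$, and let $\iint$ denote integration over $[T_1,\infty)\times\R^3$. In this section $g=g_{app}+v$, where $v$ is smooth and
\begin{equation}\label{H}
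[v]_0\leq\rho^{-1-\gamma/2}\qquad\text{for }t\geq T_1.
\end{equation}
Then $|g-m|\lesssim T_0^{-\gamma/2}$, and
\begin{equation}\label{K}
|\partial K|+\lra{q}^{-1}|K|\lesssim\rho^{-1-\gamma/2},\qquad|g^{\kappa\lambda}-m^{\kappa\lambda}|\lesssim\lra{q}\rho^{-1}.
\end{equation}

For $j=0,1$ we use the weights
\[w_j=\rho^\gamma\varpi_j(q),\qquad\varpi_j(q)=\lra{q}^{1/2-j\gamma/4}(\lra{q}-q)^{(1+\gamma)/2}.\]
Thus $w_0\sim w$ and $w_1=\lra{q}^{-\gamma/4}w_0$. The function $f=\lra{q}^b(\lra{q}-q)^{(1+\gamma)/2}$ satisfies $-\lra{q}f'/f=(1+\gamma)/2-bq/\lra{q}$. Consequently
\begin{equation}\label{dec}
-f'\sim\lra{q}^{-1}f\qquad\text{for }f=\varpi_j\text{ and for }f=\lra{q}^{-1}\varpi_j.
\end{equation}
Our norms are
\begin{align*}
\norm{\phi}_{X_j}^2&=\sup_{t\geq T_1}\int w_j\left(|\partial\phi|^2+\rho^{-1}[\phi]_0^2\right)dx+\iint w_j\left(\rho^{-1}[\phi]_0^2+\lra{q}^{-1}|\pb\phi|^2\right),\\
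\norm{F}_{Y_j}^2&=\iint\rho\,w_j|F|^2.
\end{align*}
Directly from the definitions,
\begin{equation}\label{xy}
\begin{gathered}
\norm{\rho^{-1}[\phi]_0}_{Y_j}\leq\norm{\phi}_{X_j},\qquad\norm{\rho^{-1}\lra{q}^{-1}[\phi]_0}_{Y_0}\leq\norm{\phi}_{X_1},\\
\norm{\rho^{-1}\lra{q}^{-1}\pb\phi}_{Y_j}\leq T_1^{-1/2}\norm{\phi}_{X_j}.
\end{gathered}
\end{equation}
We call $\phi$ \emph{admissible} if it is smooth and $\iint w_0\rho^{-1}[\phi]_0^2<\infty$.

\subsection{Poincar\'e's lemma}

\begin{lem}\label{poin}
If $\phi$ is smooth and has bounded support in $\{t\geq T_1\}$, then
\[\sup_{t\geq T_1}\int\frac{w_j\phi^2}{\rho\lra{q}}\,dx+\iint\frac{w_j\phi^2}{\rho\lra{q}^2}\lesssim\iint\frac{w_j}{\rho}|\partial\phi|^2.\]
\end{lem}
\begin{proof}
Let $V=\partial_t+(r/\rho)\partial_r$. Then $Vq=-t/\rho$, and the spacetime divergence of $\rho^{\gamma-1}V$ is
\[\rho^{\gamma-2}\big(2+\gamma-(2-\gamma)r/\rho\big)\geq2\gamma\rho^{\gamma-2}.\]
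Put $N=\rho^{\gamma-1}\lra{q}^{-1}\varpi_jV$. By \eqref{dec},
\[\mathrm{div}\,N\gtrsim\frac{w_j}{\rho\lra{q}^2}\cdot\frac{\lra{q}+t}{\rho}\gtrsim\frac{w_j}{\rho\lra{q}^2},\qquad |N|\lesssim N^0=\frac{w_j}{\rho\lra{q}}.\]
For $\tau\geq T_1$, the divergence theorem gives
\[\int_{t=\tau}N^0\phi^2\,dx+\int_{t\geq\tau}\phi^2\,\mathrm{div}\,N\,dx\,dt=-2\int_{t\geq\tau}\phi\,N^\alpha\partial_\alpha\phi\,dx\,dt.\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Energy estimates}

\begin{prop}\label{ene}
Assume \eqref{H}. For admissible $\phi$ and $j=0,1$, we have $\norm{\phi}_{X_j}\lesssim\|\Bg\phi\|_{Y_j}$.
\end{prop}
\begin{proof}
Suppose first that $\phi$ is scalar and has bounded support. Let
\[J^\alpha=2g^{\alpha\beta}\phi_\beta\phi_t-\delta_0^\alpha g^{\kappa\lambda}\phi_\kappa\phi_\lambda.\]
Then $-J^0\sim|\partial\phi|^2$, and
\[\partial_\alpha J^\alpha=2\phi_t\Bg\phi+2(\partial_\alpha g^{\alpha\beta})\phi_\beta\phi_t-(\partial_tg^{\kappa\lambda})\phi_\kappa\phi_\lambda.\]
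We split the inverse metric as $m-h+K$ and examine the contribution of each part to $\partial_\alpha(w_jJ^\alpha)-2w_j\phi_t\Bg\phi$. Write
\[e=w_j\left(\lra{q}^{-1}|\pb\phi|^2+\rho^{-1}|\partial\phi|^2\right).\]
The contribution of $m$ is
\[\rho^\gamma\varpi_j'\left(|\partial\phi|^2+2\phi_t\phi_r\right)-\gamma\rho^{-1}w_j\left(|\partial\phi|^2-2\phi_t\phi_r\right).\]
Both brackets are nonnegative, and their sum is $2|\partial\phi|^2$. By \eqref{dec} and $\lra{q}\lesssim\rho$, this contribution is at most $-ce$ for some $c>0$.

Both $h$ and $\partial_th$ annihilate $\ho$, so a contraction of either with $\partial\phi$ involves only $\pb\phi$. Also $\partial_\alpha h^{\alpha\beta}=O(\rho^{-2})$ and $|\partial w_j|\lesssim\lra{q}^{-1}w_j$. Together with \eqref{K}, this shows that the contributions of $h$ and $K$ are bounded by
\[Cw_j\left(\rho^{-1}\lra{q}^{-1}|\pb\phi||\partial\phi|+\rho^{-1-\gamma/2}|\partial\phi|^2\right)\lesssim T_0^{-\gamma/2}e.\]
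For large $T_0$, integration over $\{t\geq\tau\}$ now gives
\[\sup_{\tau\geq T_1}\int_{t=\tau}w_j|\partial\phi|^2\,dx+\iint e\lesssim\iint w_j|\phi_t||\Bg\phi|\leq\|\Bg\phi\|_{Y_j}\Big(\iint e\Big)^{1/2}.\]
Lemma \ref{poin} supplies the remaining terms of $\norm{\phi}_{X_j}$.

For a general admissible $\phi$, apply this estimate to $\zeta\phi$, where $\zeta=\chi((t^2+r^2)/M^2)$. The commutator $[\Bg,\zeta]\phi$ is $O(\rho^{-1}[\phi]_0)$ and is supported in $\rho\sim M$. So it tends to zero in $Y_j$ as $M\to\infty$, and Fatou's lemma finishes the proof.
\end{proof}

The next estimate is what allows $A$ to be large.

\begin{prop}\label{lin}
Assume \eqref{H}. For every admissible symmetric tensor $\phi$,
\[\norm{\phi}_{X_0}\lesssim\|\Bg\phi-\LL\phi\|_{Y_0}.\]
\end{prop}
\begin{proof}
We may assume that the right hand side is finite. By \eqref{b0} and admissibility, $\LL\phi\in Y_0$. Hence $\norm{\phi}_{X_0}<\infty$ by Proposition \ref{ene}. Put
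\[\mathcal E=\|\Bg\phi-\LL\phi\|_{Y_0}+T_0^{-\gamma/8}\norm{\phi}_{X_0}.\]
By \eqref{b0} and \eqref{xy},
\begin{equation}\label{l1}
\Bg\phi=\mathcal B\phi+F,\qquad\norm{F}_{Y_1}\leq\norm{F}_{Y_0}\lesssim\mathcal E.
\end{equation}

The components of $\phi^{(1)}$ and $\phi^{(2)}$ are sums of terms $p\,\phi_{\alpha\beta}$, where $p=\psi p_0(\omega)$ and $p_0$ is smooth. For $|q|<t/4$, the expression $m^{\kappa\lambda}\partial_\kappa p\,\partial_\lambda\phi$ involves only angular derivatives. For $|q|\geq t/4$, it is $O(\rho^{-2}\lra{q}|\partial\phi|)$. With \eqref{K} we obtain
\[\big|[\Bg,p]\phi\big|\lesssim\rho^{-1}|\pb\phi|+\rho^{-2}\lra{q}[\phi]_0.\]
Here we use the weaker weight. Since $w_1=\lra{q}^{-\gamma/4}w_0$ and $\lra{q}\lesssim\rho$,
\begin{equation}\label{l2}
\|[\Bg,p]\phi\|_{Y_1}^2\lesssim\iint\rho^{-\gamma/4}w_0\left(\lra{q}^{-1}|\pb\phi|^2+\rho^{-1}[\phi]_0^2\right)\lesssim\mathcal E^2.
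\end{equation}

Now apply Proposition \ref{ene} to $\phi^{(1)}$ and $\phi^{(2)}$ with $j=1$, and then to $\phi$ with $j=0$. By \eqref{l1}, \eqref{l2}, \eqref{b1}, \eqref{b2} and \eqref{xy}, we get in turn
\begin{align*}
\|\phi^{(1)}\|_{X_1}&\lesssim\mathcal E,\\
\|\phi^{(2)}\|_{X_1}&\lesssim\mathcal E+\|\phi^{(1)}\|_{X_1},\\
\norm{\phi}_{X_0}&\lesssim\mathcal E+\|\phi^{(1)}\|_{X_1}+\|\phi^{(2)}\|_{X_1}.
\end{align*}
Thus $\norm{\phi}_{X_0}\lesssim\mathcal E$. For large $T_0$, the second term of $\mathcal E$ is absorbed by the left hand side.
\end{proof}

\section{Continuity Argument}\label{smp}

\subsection{Setup}
For $T>T_0$ we consider the following problem for $v=v^T$, with $g=g_{app}+v$:
\begin{equation}\label{eqn}
\Bg v-\LL v-\mathcal R(v)=-\chi(t/T)P(g_{app}),\qquad v=0\quad\text{for }t\geq2T.
\end{equation}
By \eqref{expand}, a solution satisfies $P(g)=0$ for $t\leq T$.

The system \eqref{eqn} has a scalar principal part and a source with bounded support. By the standard local theory \cite{Ho,So}, it has a smooth solution with bounded support for $t$ near $2T$. This solution continues backward as long as $v$ stays small and its derivatives of order at most five stay bounded. Let
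\[E_n(T_1)=\sum_{|I|\leq n}\norm{Z^Iv}_{X_0},\qquad E_{-1}=0,\]
where the norms are taken over $t\geq T_1$.

\begin{prop}\label{cont}
If $T_0$ is large enough, then for every $T>T_0$ the solution $v^T$ exists for all $t\geq T_0$ and satisfies $[v^T]_4\leq\rho^{-1-\gamma/2}$. For all $n$ and $I$ we have, uniformly in $T$,
\[E_n(T_0)\lesssim_n1,\qquad|Z^Iv^T|\lesssim_I\min\big\{\rho^{-1},\ \rho^{-1-\gamma/2}\lra{q_+}^{3/4}\big\}.\]
\end{prop}

The proof occupies the rest of this section.

\subsection{Pointwise bounds}
We claim that for $t\geq T_1$,
\begin{equation}\label{pt}
[v]_n\lesssim E_{n+2}(T_1)\,\rho^{-1-\gamma/2}\lra{q}^{-1}\lra{q_+}^{1/2+\gamma/4}.
\end{equation}
In the formula for $w_0$, replace $\rho$ by $\widetilde\rho=(t^2+r^2)^{1/2}$ and $q$ by $(r^2-t^2)/\widetilde\rho$. We get a smooth weight $\widetilde w\sim w$ with $|Z^J\widetilde w^{1/2}|\lesssim\widetilde w^{1/2}$. Apply \eqref{ks} to $\widetilde w^{1/2}\partial Z^Iv$. For $|I|\leq n$ this gives
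\[|\partial Z^Iv|\lesssim E_{n+2}\,\rho^{-1-\gamma/2}\lra{q_-}^{-1-\gamma/4}\lra{q_+}^{-1/2+\gamma/4}.\]
Now integrate $\partial_tZ^Iv$ from $t=\infty$ at fixed $x$. Along this line $\rho$ increases with $t$, and the last two factors are integrable as $q\to-\infty$. This proves \eqref{pt}. In particular $[v]_n\lesssim E_{n+2}\rho^{-1-\gamma/2}$.

\subsection{The commuted equation}

\begin{lem}\label{comm}
Let $v$ solve \eqref{eqn} and satisfy \eqref{H}. Let $n'=\lfloor n/2\rfloor+1$, and assume that $[v]_{n'}\leq B\rho^{-1-\gamma/2}$. Then for $|I|\leq n$,
\[|(\Bg-\LL)Z^Iv|\lesssim_{n,B}\left(\rho^{-2}+[v]_{n'}\right)[v]_n+\rho^{-1}\lra{q}^{-1}[v]_{n-1}+\rho^{-3}\lra{q_-}^{-\gamma}1_{\C}.\]
\end{lem}
\begin{proof}
We have
\[\Box Z^Iv=\widehat Z^I\Big(h^{\kappa\lambda}\partial_\kappa\partial_\lambda v-K^{\kappa\lambda}\partial_\kappa\partial_\lambda v+\LL v+\mathcal R(v)-\chi(t/T)P(g_{app})\Big).\]
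In each of the first three terms, the part in which all of $Z^I$ falls on $v$ belongs to $(\Bg-\LL)Z^Iv$. We estimate what is left. Note that $\lra{q}[v]_{n'}\lesssim1$, so $Z^Jv$ is bounded for $|J|\leq n'$.

Since $h^{ij}\omega_i=0$, we can write $h^{\kappa\lambda}\partial_\kappa\partial_\lambda=r^{-1}h^{ij}\omega_l\Omega_{li}\partial_j$. The coefficients lie in $S^{-2,0}$, so the first term leaves $O(\rho^{-2}[v]_n)$.

The second term leaves products $Z^JK\,\partial^2Z^{J'}v$ with $|J|+|J'|\leq n$ and $|J'|<n$. By the chain rule and \eqref{dz}, such a product is bounded by
\[C\left(\lra{q}[v]_{|J|}+\rho^{-2}\right)\lra{q}^{-1}[v]_{|J'|+1}.\]
Both $|J|$ and $|J'|+1$ are at most $n$, and one of them is at most $n'$.

The coefficients of $\partial v$ and $v$ in $\LL v$ lie in $S^{-1,-1}$ and $S^{-1,-2}$. So the third term leaves $O(\rho^{-1}\lra{q}^{-1}[v]_{n-1})$.

For $\mathcal R(v)$ we use \eqref{mono}. After $j$ vector fields are applied, $v$ and $\partial v$ are bounded by $C\lra{q}[v]_j$ and $C[v]_j$. The factors $\partial^kh$ and $W$ are bounded by $C\rho^{-1}\lra{q}^{-k}$ and $C\rho^{-2}$. At most one factor involving $v$ receives more than $n/2$ vector fields. Hence the first three monomials contribute $O([v]_{n'}[v]_n)$, and the other five contribute $O(\rho^{-2}[v]_n)$. If the factor of highest order comes from the smooth coefficient, we obtain the same bounds by using $\lra{q}[v]_{n'}\lesssim1$.

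Finally, $Z^J\chi(t/T)=O(1)$ on $\C$, so the last term is controlled by Proposition \ref{app}.
\end{proof}

The source term has a small norm:
\[\norm{\rho^{-3}\lra{q_-}^{-\gamma}1_\C}_{Y_0}^2\lesssim\int_{T_1}^\infty t^{\gamma-3}\int_{|q|\leq t/2}\varpi_0\lra{q_-}^{-2\gamma}\,dq\,dt\lesssim\int_{T_1}^\infty t^{-1-\gamma/2}\,dt\lesssim T_1^{-\gamma/2}.\]
Under the hypotheses of Lemma \ref{comm}, Proposition \ref{lin} and \eqref{xy} therefore give
\begin{equation}\label{En}
E_n(T_1)^2\lesssim_{n,B}\iint\rho^{-1-\gamma}w_0[v]_n^2+E_{n-1}(T_1)^2+T_1^{-\gamma/2}.
\end{equation}

\subsection{Energy estimates with $n\leq6$}
Suppose that $v$ exists for $t\geq T_1\geq T_0$, and that $E_6(T_1)\leq T_0^{-\gamma/8}$. This holds for $T_1=2T$. By \eqref{pt}, we have $[v]_4\leq\rho^{-1-\gamma/2}$ if $T_0$ is large. So \eqref{H} holds, and \eqref{En} applies with $B=1$ for all $n\leq6$.

The integral in \eqref{En} is $O(T_0^{-\gamma}E_n^2)$ and can be absorbed. Induction on $n$ gives $E_6(T_1)\lesssim T_0^{-\gamma/4}$. For large $T_0$ this implies $E_6(T_1)\leq\frac12T_0^{-\gamma/8}$. Since $E_6$ is continuous in $T_1$, the solution extends to $t\geq T_0$ with these bounds. We place no restriction on $T_0$ in the rest of this section.

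\subsection{Energy estimates with $n\geq7$}
Assume that $E_{n-1}(T_0)$ is bounded uniformly in $T$. Since $n'\leq n-3$, \eqref{pt} verifies the hypothesis of Lemma \ref{comm}, with $B$ depending on $n$. We split the integral in \eqref{En} at a time $T_n$. For $t\leq T_n$ we use the fixed time part of the norm $X_0$. For all $T_1\geq T_0$ we obtain
\[E_n(T_1)^2\leq C_n+C_nT_n^{-\gamma}E_n(T_1)^2+C_n\int_{T_1}^{\max\{T_1,T_n\}}E_n(\tau)^2\,d\tau.\]
Choose $T_n$ so that $C_nT_n^{-\gamma}\leq1/2$. Gronwall's inequality then bounds $E_n(T_0)$ uniformly in $T$. By \eqref{pt}, we also get $|Z^Iv|\lesssim_I\rho^{-1-\gamma/2}\lra{q_+}^{3/4}$ for every $I$.

\subsection{Decay outside the light cone}
It remains to prove $|Z^Iv|\lesssim\rho^{-1}$. By \eqref{pt}, for every $n$ we have
\[[v]_n\lesssim\rho^{-1-\gamma/2},\qquad[v]_n^2\lesssim\rho^{-2-\gamma}\lra{q}^{-1+\gamma/2}\lesssim\rho^{-2-\gamma/2}\lra{q}^{-1}.\]
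Moreover, \eqref{dz} gives $|(\Bg-\Box)Z^Iv|\lesssim(\rho^{-1}\lra{q}^{-1}+[v]_0)[v]_{|I|+1}$. Combining this with Lemma \ref{comm} and \eqref{b0}, we find
\[|\Box Z^Iv|\lesssim\rho^{-3}+\rho^{-2-\gamma/2}\lra{q}^{-1}.\]
Hence, by \eqref{adv},
\[|Z^Iv|\lesssim\rho^{-1}+\rho^{-\gamma/2}\,\frac1r\int_{t-r}^{t+r}\frac{d\eta}{\lra{\eta}}\lesssim\rho^{-1}+\rho^{-1-\gamma/2}\ln(2+\rho)\lesssim\rho^{-1}.\]
This completes the proof of Proposition \ref{cont}.

\section{Limit as $T\to\infty$}

\subsection{Existence of the limit}
By Proposition \ref{cont} and the Arzel\`a--Ascoli theorem, $v^T$ converges along a sequence $T\to\infty$, locally uniformly with all derivatives. The limit $v$ satisfies the pointwise bounds of that proposition. By Fatou's lemma, it also satisfies the energy bounds. The metric $g=g_{app}+v$ solves $P(g)=0$ for $t\geq T_0$. This proves (ii) and the inequality in (i).

We record an expansion of the Christoffel symbols. Let
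\[\Theta^\lambda_{\alpha\beta}=\tfrac12\left(\ho_\alpha A_\beta^{\ \lambda}+\ho_\beta A_\alpha^{\ \lambda}-L^\lambda A_{\alpha\beta}\right).\]
By \eqref{dh}, \eqref{dz} and the bound $[v]_4\leq\rho^{-1-\gamma/2}$,
\begin{equation}\label{chr}
\begin{aligned}
\Gamma^\lambda_{\alpha\beta}&=\psi r^{-1}\Theta^\lambda_{\alpha\beta}+O(\rho^{-1-\gamma/2}),\\
\partial_\kappa\Gamma^\lambda_{\alpha\beta}&=\psi r^{-1}\ho_\kappa\partial_q\Theta^\lambda_{\alpha\beta}+O(\rho^{-1-\gamma/2}\lra{q}^{-1}).
\end{aligned}
\end{equation}
The constants here do not depend on $T_0$. By \eqref{data},
\begin{equation}\label{theta}
m^{\alpha\beta}\Theta^\lambda_{\alpha\beta}=L^\alpha\Theta^\lambda_{\alpha\beta}=\ho_\lambda\Theta^\lambda_{\alpha\beta}=\Theta^\lambda_{\lambda\beta}=0.
\end{equation}

\subsection{The gauge condition}

\begin{prop}
If $T_0$ is large enough, then $\Gamma_\alpha=W_\alpha$ and $\Ric(g)=0$.
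\end{prop}
\begin{proof}
Regard $D_\alpha=\Gamma_\alpha-W_\alpha$ as the components of a one-form. By \eqref{ric} and $P(g)=0$, we have $\Ric_{\alpha\beta}=\nabla_{(\alpha}D_{\beta)}$. The contracted Bianchi identity then gives
\[\nabla^\alpha\nabla_\alpha D_\beta+\Ric_\beta{}^\lambda D_\lambda=0.\]
In coordinates this reads
\[\Bg D_\beta=g^{\alpha\kappa}\left(\Gamma^\lambda_{\alpha\kappa}\partial_\lambda D_\beta+2\Gamma^\lambda_{\alpha\beta}\partial_\kappa D_\lambda+(\partial_\kappa\Gamma^\lambda_{\alpha\beta})D_\lambda\right)-\Ric_\beta{}^\lambda D_\lambda+O(|\partial g|^2|D|).\]
Insert \eqref{chr} and use \eqref{theta}. The leading parts of the first and third terms vanish, and so does the leading part of the Ricci tensor. In the leading part of the second term, $\partial_\kappa$ may be replaced by $\pb_\kappa$. Therefore
\begin{equation}\label{D}
|\Bg D|\lesssim\rho^{-1}\lra{q}^{-1}|\pb D|+\rho^{-1-\gamma/2}[D]_0.
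\end{equation}

By Proposition \ref{app}, $\Gamma(g_{app})-W\in S^{-2,0}$. Hence $[D]_0\lesssim[v]_1+\rho^{-2}\lra{q}^{-1}1_\C$. Since
\[\iint_\C w_0\rho^{-5}\lra{q}^{-2}\lesssim\int_{T_0}^\infty t^{-3+3\gamma/2}\,dt<\infty,\]
$D$ is admissible, with $T_1=T_0$. By \eqref{D} we have $\Bg D\in Y_0$, so $\norm{D}_{X_0}$ is finite by Proposition \ref{ene}. The same proposition, \eqref{D} and \eqref{xy} now give $\norm{D}_{X_0}\lesssim T_0^{-\gamma/2}\norm{D}_{X_0}$. Thus $D=0$ when $T_0$ is large.
\end{proof}

\subsection{End of the proof of Theorem \ref{mthm}}
Parts (i) and (ii) are proved. We deduce (iii) and (iv) from them.

\subsubsection*{Completeness}
Consider a future directed causal geodesic. A dot denotes the derivative in the affine parameter, a prime denotes $d/dt$, and $V=\dot x/\dot t$ is the spacetime velocity. Put $V_r=\omega_iV^i$, so that $q'=\ho_\alpha V^\alpha=V_r-1$. Since $|g-m|\lesssim t^{-1}$, we have $V_r^2+|\Pi V|^2\leq1+C/t$. It follows that
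\[|q'|+|\Pi V|^2\leq3(-q'+C/t).\]
Also $|\Theta^\lambda_{\alpha\beta}V^\alpha V^\beta|\lesssim\lra{q}^{-1-\gamma}(|q'|+|\Pi V|^2)$. Let $\Sigma(q)=\int_q^\infty\lra{p}^{-1-\gamma}dp$, which is bounded. Then \eqref{chr} gives
\[|\Gamma^\lambda_{\alpha\beta}V^\alpha V^\beta|\leq Ct^{-1}\frac{d}{dt}\Sigma(q)+Ct^{-1-\gamma/2}.\]
After an integration by parts, we see that $\int|\Gamma^\lambda_{\alpha\beta}V^\alpha V^\beta|\,dt$ is bounded, uniformly over all causal geodesic segments. The geodesic equations are
\[(\ln\dot t)'=-\Gamma^0_{\alpha\beta}V^\alpha V^\beta,\qquad(V^\lambda)'=\left(V^\lambda\Gamma^0_{\alpha\beta}-\Gamma^\lambda_{\alpha\beta}\right)V^\alpha V^\beta.\]
So $\dot t$ stays comparable to its initial value, and the geodesic is future complete. Moreover, $V$ converges as $t\to\infty$.

\subsubsection*{Null geodesics}
Let the geodesic be null, and normalize it so that $\dot t\sim1$. Then $V\to(1,\omega_*)$ with $|\omega_*|=1$. Hence $x/t\to\omega_*$ and $V_r\to1$.

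Let $\Omega$ be a rotation. The derivative of $g(\dot x,\Omega)$ in the affine parameter is $\frac12(\mathrm{Lie}_\Omega g)(\dot x,\dot x)$. The tensor $\mathrm{Lie}_\Omega h$ annihilates $\partial_t$ and $\partial_r$. By (ii), we therefore have
\begin{equation}\label{ang}
|g(\dot x,\Omega)'|\lesssim t^{-1}|\Pi V|^2+t^{-1-\gamma/2}\lra{q_+},\qquad r|\Pi V|\lesssim1+\sum_\Omega|g(\dot x,\Omega)|.
\end{equation}
When $V_r\geq0$, the identity $g(V,V)=0$ gives
\begin{equation}\label{qd}
|q'|\lesssim|\Pi V|^2+t^{-1-\gamma/2}\lra{q_+}.
\end{equation}
Since $q'\leq C/t$, we know that $\lra{q_+}\lesssim\ln t$ for large $t$. Then \eqref{ang} gives $|\Pi V|\lesssim t^{-1}\ln t$, and \eqref{qd} shows that $q$ has a finite limit $q_*$. By \eqref{dh} and (ii),
\begin{align*}
R_{0i0j}&=\tfrac12\left(\partial_t\partial_ig_{0j}+\partial_t\partial_jg_{0i}-\partial_i\partial_jg_{00}-\partial_t^2g_{ij}\right)+O(|\partial g|^2)\\
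&=-\tfrac12\psi r^{-1}\partial_qA_{ij}+O(\rho^{-1-\gamma/2}).
\end{align*}
This gives the limit of the curvature in (iii).

Conversely, fix $(q_*,\omega_*)$. For large $T$, take the null geodesic through $(T,(T+q_*)\omega_*)$ which has $\dot t=1$, $\Pi V=0$ and $V_r>0$ at that point. Suppose that $|q-q_*|\leq1$, $|\Pi V|\leq t^{-3/4}$ and $V_r\geq1/2$ on an interval $[t_1,T]$. On this interval, \eqref{ang} and \eqref{qd} give
\[|\Pi V|\lesssim t^{-1},\qquad|q'|\lesssim t^{-1-\gamma/2},\qquad|\omega'|\lesssim t^{-2},\]
with constants depending on $q_*$. These bounds improve the three assumptions if $t_1$ is large. By continuity they hold on $[T_*,T]$, where $T_*$ is independent of $T$. As $T\to\infty$, the positions and velocities at time $T_*$ converge along a sequence. The limiting null geodesic tends to $(q_*,\omega_*)$. This proves (iii).

\subsubsection*{The ADM energy}
Let $H=g-m$. By (ii) and \eqref{dz}, $|\partial^kH|\lesssim\rho^{-1}\lra{q}^{-k}$, which is the asserted asymptotic flatness. Let $R^{(1)}$ and $R^{(2)}$ be the parts of $\Ric(g)$ that are linear and quadratic in $H$. Let $G^{(1)}=R^{(1)}-\frac12m\,\mathrm{tr}_mR^{(1)}$. From $\Ric(g)=0$ we get
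\[R^{(1)}=-R^{(2)}+O(\rho^{-3}\lra{q}^{-2}),\qquad|G^{(1)}|\lesssim\rho^{-2}\lra{q}^{-2}.\]
Since $2G^{(1)}_{00}=\partial_i\partial_jH_{ij}-\partial_i\partial_iH_{jj}$, the ADM energy of a slice is
\[\frac1{16\pi}\lim_{M\to\infty}\int_{r=M}(\partial_jH_{ij}-\partial_iH_{jj})\omega_i\,dS=\frac1{8\pi}\int G^{(1)}_{00}(t,x)\,dx.\]
It does not depend on $t$, because $\partial^\alpha G^{(1)}_{\alpha0}=0$ and $G^{(1)}=O(r^{-4})$ as $r\to\infty$.

Now let $t\to\infty$ with $(q,\omega)$ fixed. Then
\[(rH,\ r\partial_\kappa H,\ r\partial_\kappa\partial_\lambda H)\to(U,\ \ho_\kappa A,\ \ho_\kappa\ho_\lambda A_q).\]
We evaluate the quadratic part of \eqref{ric} on these limits. The first term gives zero. The quadratic part of $\Gamma_\beta$ is $-H^{\kappa\lambda}(\partial_\kappa H_{\lambda\beta}-\frac12\partial_\beta H_{\kappa\lambda})$, so the second term gives $\frac12(|A|^2+U_{ij}\partial_qA_{ij})\ho\otimes\ho$. By Lemma \ref{alg}, the third gives $-\frac14|A|^2\ho\otimes\ho$. Since $\ho\otimes\ho$ is traceless,
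\[r^2G^{(1)}_{00}\to-\tfrac14|A|^2-\tfrac12U_{ij}\partial_qA_{ij}=\tfrac14|A|^2-\tfrac12\partial_q(U_{ij}A_{ij}).\]
The convergence is dominated by $C\lra{q}^{-2}$, and $U_{ij}A_{ij}\to0$ as $q\to\pm\infty$. Integrating in $(q,\omega)$ proves (iv).

\subsection{Uniqueness}
Let $\widetilde g=g_{app}+\widetilde v$ be another solution of \eqref{eve} that satisfies (i) and (ii). Then $P(\widetilde g)=0$ by \eqref{ric}. The difference $\phi=\widetilde v-v$ is admissible by (i). For large $t$, \eqref{expand} gives
\[\Bg\phi-\LL\phi=(g^{\kappa\lambda}-\widetilde g^{\kappa\lambda})\partial_\kappa\partial_\lambda\widetilde v+\mathcal R(\widetilde v)-\mathcal R(v).\]
By (ii), \eqref{dz} and \eqref{mono}, the right hand side is $O(\rho^{-1-\gamma/2}[\phi]_0)$, with a constant depending on $\widetilde g$. Proposition \ref{lin} shows that $\norm{\phi}_{X_0}$ is finite and that $\norm{\phi}_{X_0}\lesssim T_1^{-\gamma/2}\norm{\phi}_{X_0}$. Hence $\phi=0$ for $t\geq T_1$, once $T_1$ is large. Local uniqueness for \eqref{red} and finite speed of propagation then give $\phi=0$ for all $t\geq T_0$. \qed

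\end{document}
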